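\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\allowdisplaybreaks

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\dx}{d^{\times}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
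\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Kloosterman Zeta Function for $\SL_r(\BZ)$]{On the Natural Boundary of the Kloosterman Zeta Function for $\SL_r(\BZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kloosterman zeta function attached to the long Weyl element of $\SL_r(\BZ)$ has a natural boundary, for every $r\geq 4$ and every pair of nondegenerate characters. Thus Selberg's meromorphic continuation for $r=2$ has no analogue for these groups. The obstruction is that cusp forms on congruence subgroups of $\SL_2(\BZ)$ of arbitrarily large level produce poles. It also follows that the Linnik conjecture for $\SL_r(\BZ)$, for any one $r\geq 3$, implies Selberg's eigenvalue conjecture at all levels. Our tools are the Poincar\'e series of Cogdell and Piatetski-Shapiro and the action of the Weyl element on Kirillov models.
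\end{abstract}

\maketitle

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}

Selberg \cite{Selberg} proved that the Dirichlet series $\sum_c S(m,n;c)c^{-1-s}$ formed with the classical Kloosterman sums continues meromorphically to the whole plane. Its poles on the line $\Re s=0$ come from the Maa\ss\ cusp forms for $\SL_2(\BZ)$. This link with spectral theory underlies the progress on Linnik's conjecture made by Kuznetsov \cite{Kuznetsov} and by Goldfeld and Sarnak \cite{GS}.

Kloosterman sums for $\SL_r(\BZ)$ were introduced by Bump, Friedberg and Goldfeld \cite{BFG} for $r=3$, and by Friedberg \cite{Friedberg} and Stevens \cite{Stevens} in general. The sum attached to the long Weyl element has $r-1$ independent moduli, so its zeta function $Z(\bs)$ has $r-1$ complex variables. Such zeta functions were the subject of Goldfeld's address \cite{Goldfeld}, and the first question about them is whether Selberg's theorem persists: does $Z(\bs)$ continue meromorphically to $\BC^{r-1}$?

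For $r=3$, a continuation of the Kloosterman zeta function is asserted without proof in \cite[(1.20)]{BFG}; see the account in \cite[\S 1]{Bu1}. The furthest results are due to Buttcane \cite{Bu0,Bu1,Bu2}, also for $r=3$. He treats a zeta function with an exponential weight that suppresses the terms whose two moduli are far apart. For the unweighted function he obtains a partial continuation for one choice of signs, and he identifies those terms as the obstacle to going further. We know of no earlier result that decides the question for any $r\geq3$.

Our method comes from rank one. Cogdell and Piatetski-Shapiro \cite{CPS} form a {\it single} Poincar\'e series from a function that lives on the open Bruhat cell and is a product in the Bruhat coordinates. Its Whittaker function is then exactly a smoothed sum of Kloosterman sums, while its spectral components are read off from the kernel by which the Weyl element acts on the Kirillov model. No $K$-type has to be fixed. Qi \cite{Qi} carried this out for arbitrary cofinite, non-cocompact subgroups of $\PGL_2(\BC)$, and our computation in \S\ref{sec: spectral side} is modelled on his. Ye \cite{Ye} and Buttcane \cite{Bu2} have used such series on groups of higher rank.

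\vskip 5 pt

In this note we answer the question in the negative for all $r\geq4$: the function $Z(\bs)$ has a natural boundary. The singularities are not produced by automorphic forms on $\SL_r(\BZ)$, but by the Maa\ss\ forms of {\it all congruence subgroups} of $\SL_2(\BZ)$, whose spectral parameters are dense. Accordingly, we apply the method above on a Levi factor $\GL_2$, with test functions at the finite places that are dictated by $\SL_r(\BZ)$.

If all moduli but one are frozen, the Kloosterman sum becomes an orbital integral on $\GL_2$ whose level is polynomial in the frozen moduli. This descent is of the kind used by Jacquet \cite{Jacquet}. Explicit decompositions into classical Kloosterman sums are given in \cite{BB,KN} for $r=3$ and in \cite{ON} for $r=4$, and congruence subgroups are used in \cite{BM} to treat classical Kloosterman sums with periodic weights. Combining the Poincar\'e series with the resolvent, as in \cite{Selberg,GS}, we continue $Z(\bs)$ up to the imaginary axis in the free variable.

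The main difficulty is to show that the expected poles do not cancel. Many cusp forms might share an eigenvalue, and their contributions have no fixed sign. We resolve this by showing that two adjacent moduli are enough to produce the Hecke operators of $\GL_2$, as well as a test function that detects any suitably twisted newform. A single automorphic representation can then be isolated from the residue.

For $r=3$ we fall short of a complete answer. We prove that every congruence eigenvalue gives a pole for {\it some} pair of characters, but not that a fixed pair has a natural boundary.

\section{Notations and Statement of Theorem}

\subsection{ }
Let $U$ and $U^-$ be the groups of upper and lower unipotent $r\times r$ matrices. For positive integers $\bc=(c_1,\dots,c_{r-1})$, put $c_0=c_r=1$ and $\bc^*=\diag(c_1/c_0,\dots,c_r/c_{r-1})$. Thus $U^-\bc^*U$ consists of the matrices whose leading principal minors are $c_1,\dots,c_r$. For $\bm,\bn\in(\BZ\smallsetminus\{0\})^{r-1}$ define
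\[
Kl(\bm,\bn;\bc)=\sum_{u^-,\,u} e\Big(\sum_{i=1}^{r-1}\big(m_iu^-_{i+1,i}+n_iu_{i,i+1}\big)\Big),\qquad e(x)=e^{2\pi ix},
\]
where $u^-\in U^-(\BZ)\backslash U^-(\BQ)$ and $u\in U(\BQ)/U(\BZ)$ are subject to $u^-\bc^*u\in\SL_r(\BZ)$. Left multiplication by the long Weyl element turns this into the usual long element Kloosterman sum, up to the order and signs of the indices. The Kloosterman zeta function is
\[
Z(\bs)=Z(\bm,\bn;\bs)=\sum_{\bc}\frac{Kl(\bm,\bn;\bc)}{c_1^{1+s_1}\cdots c_{r-1}^{1+s_{r-1}}}.
\]
It converges absolutely when all $\Re s_i>1$ (see \cite{DR}). We put $N=\prod_i|m_in_i|$.

\subsection{ }
Let $G=\GL_2$, and write
\[
u_y=\begin{pmatrix}1&y\\&1\end{pmatrix},\quad u^-_x=\begin{pmatrix}1&\\x&1\end{pmatrix},\quad \underline y=\begin{pmatrix}y&\\&1\end{pmatrix},\quad d_t=\begin{pmatrix}t&\\&t^{-1}\end{pmatrix},\quad w=\begin{pmatrix}&1\\1&\end{pmatrix}.
\]
Let $U_2^-$ be the group of the $u_x^-$. Let $\BA=\BR\times\BA_f$ be the adeles of $\BQ$, and let $\psi=\psi_\infty\psi_f=\prod_v\psi_v$ be the character of $\BQ\backslash\BA$ with $\psi_\infty(x)=e(-x)$. Put $K_p=G(\BZ_p)$ and $K=\prod_pK_p$, and let $K(Q)\subset K$ be the principal congruence subgroup of level $Q$. At the finite places, Haar measures give volume $1$ to the integral points. The matrices $d_t$, with $t>0$, are always placed in $G(\BR)$.

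Let $Z_+\subset G(\BR)$ be the positive scalars and $\CX=Z_+G(\BQ)\backslash G(\BA)$. By a cuspidal representation $\pi$ we mean an irreducible cuspidal subspace of $L^2(\CX)$, and $\lambda_\pi$ denotes its unitarily normalized Hecke eigenvalues. The symbol $\propto$ means equality up to a nonzero constant factor.

\subsection{ }
Let $X_0,X_+,X_-\in\mathfrak{sl}_2(\BR)$ be the generators of $d_{e^t}$, $u_t$, $u^-_t$, acting by right differentiation. We normalize the Casimir operator as
\[
\Omega=(X_0-1)^2+4X_+X_-,
\]
so that its eigenvalue $\sigma^2$ corresponds to the Laplace eigenvalue $(1-\sigma^2)/4$. Put $I=(i\BR\smallsetminus\{0\})\cup(0,1)$. For $\sigma\in I$, let $\Pi(\sigma)$ be the set of cuspidal representations on which $\Omega=\sigma^2$, and let
\[
\Sigma=\{\sigma\in I:\Pi(\sigma)\neq\varnothing\}.
\]
Thus $\Sigma$ records the eigenvalues other than $\frac14$ of the Maa\ss\ cusp forms of weight $0$ or $1$ on all congruence subgroups of $\SL_2(\BZ)$. Let $\CE$ be the closure of $\Sigma\cap(0,1)$. Selberg's eigenvalue conjecture states that $\CE$ is empty, and $\CE\subset[0,\frac7{32}]$ by \cite{KS}.

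Fix $1\leq k\leq r-1$. Let $\Sigma_k(\bm,\bn)$ be the set of $\sigma\in\Sigma$ such that some $\pi\in\Pi(\sigma)$ is unramified at the primes dividing $N$ and has $\lambda_\pi(|m_k|)\lambda_\pi(|n_k|)\neq0$. If $N=1$, this is all of $\Sigma$.

\subsection{ }
Write $\bs'=(s_j)_{j\neq k}$ and $\bc'=(c_j)_{j\neq k}$. Set $A=r^2+9$ and
\[
\mathcal D_k=\{\bs:\ \Re s_k>0,\ s_k\notin\CE,\ \Re s_j>A\text{ for }j\neq k\}.
\]
Our singularities will not be isolated, so we define residues by limits. For $\sigma\in I$ let
\[
\Res_\sigma\Phi=\lim_{\epsilon\to0+}(s-\sigma)\Phi(s),\qquad s=\begin{cases}\sigma+\epsilon,&\text{if }\sigma\in i\BR,\\ \sigma+i\epsilon,&\text{if }\sigma\in(0,1).\end{cases}
\]
We apply this to $Z$ in the variable $s_k$, and call $\sigma$ a {\it pole} of $Z$ if $\Res_\sigma Z$ is not identically zero as a function of $\bs'$.

\subsection{Main Theorem}

\begin{thm}\label{thm: main}
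Let $r\geq3$, $1\leq k\leq r-1$ and $\bm,\bn\in(\BZ\smallsetminus\{0\})^{r-1}$.
\begin{itemize}
\item[(1)] $Z(\bs)$ extends holomorphically to $\mathcal D_k$. For each $\sigma\in I$ the residue $\Res_\sigma Z$ exists and is holomorphic for $\Re s_j>A$, $j\neq k$. All poles lie in $\Sigma$.
\item[(2)] Let $r\geq4$ and $(r,k)\neq(4,2)$. Then every point of $\Sigma_k(\bm,\bn)$ is a pole, and the closure of this set contains $i\BR$. The function $Z$ has no meromorphic continuation from $\mathcal D_k$ to a neighbourhood of any point with
\[
\Re s_k=0,\qquad \Re s_j>A\quad(j\neq k).
\]
\item[(3)] Let $r=3$. Then every point of $\Sigma$ is a pole of $Z(\bm,\bn;\bs)$ for some choice of $\bm,\bn$.
\end{itemize}
In particular, if $r\geq4$, then $Z(\bm,\bn;\bs)$ does not continue meromorphically to $\BC^{r-1}$ for any $\bm,\bn$.
\end{thm}

\begin{cor}\label{cor: Selberg}
Let $r\geq4$ and $\bm=\bn=(1,\dots,1)$. Selberg's eigenvalue conjecture for all congruence subgroups of $\SL_2(\BZ)$ holds if and only if $Z(\bs)$ extends holomorphically to $\Re s_1>0$, $\Re s_2,\dots,\Re s_{r-1}>A$. In particular, it follows from the bound of Linnik type
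\[
\sum_{c_1\leq Y_1,\,\dots,\,c_{r-1}\leq Y_{r-1}}\frac{Kl(\bm,\bn;\bc)}{c_1\cdots c_{r-1}}\ll_{\bm,\bn,\epsilon}(Y_1\cdots Y_{r-1})^\epsilon,\qquad Y_i\geq1.
\]
For $r=3$ the same is true if the conditions are imposed for all $\bm,\bn$.
\end{cor}

\begin{rem}
If $N=1$, then the poles in {\rm(2)} are exactly the points of $\Sigma$. For $r=3$, part {\rm(3)} excludes a continuation whose polar set lies in a locally finite family of hypersurfaces independent of $\bm,\bn$, as it does for $r=2$. The natural boundary survives summation over the signs of $\bn$; see \S{\rm\ref{sec: signs}}. We have not tried to optimize $A$.
\end{rem}

\section{\texorpdfstring{Spectral Analysis of $L^2(\CX)$}{Spectral Analysis of L2(X)}}

From now on $m=m_k$ and $n=n_k$. Implied constants may depend on $m$ and $n$.

\subsection{The Casimir Operator}\label{sec: Casimir}
The operator $\Omega$ is essentially self-adjoint on $L^2(\CX)$ and commutes with $G(\BA)$. We use the following consequences of the spectral decomposition \cite{GJ} and of the classification of the unitary representations of $G(\BR)$. On the continuous part, $\Omega$ is nonpositive and has no eigenvectors. The residual part consists of characters of the determinant, on which $\Omega=1$. On a cuspidal representation, $\Omega$ is either $\sigma^2$ with $\sigma\in\Sigma$ or the square of an integer. For a given eigenvalue and a given $Q$, only finitely many constituents have $K(Q)$-fixed vectors.

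Hence $(\Omega-s^2)^{-1}$ is holomorphic for $0<\Re s<2$, $s\notin\CE\cup\{1\}$, and has a simple pole at $s=1$. Let $\sigma\in I$, and let $\mathrm{pr}_\sigma$ be the orthogonal projection onto $\bigoplus_{\pi\in\Pi(\sigma)}\pi$. On the path defining $\Res_\sigma$ we have $|\Im s^2|=2|\sigma|\epsilon$. The spectral theorem therefore gives
\begin{equation}\label{eq: strong limit}
\big\|(s-\sigma)(\Omega-s^2)^{-1}\big\|\leq\frac1{2|\sigma|},\qquad (s-\sigma)(\Omega-s^2)^{-1}\longrightarrow-\frac{\mathrm{pr}_\sigma}{2\sigma}\quad\text{strongly}.
\end{equation}

Let $\mathscr S_Q$ be the space of smooth $K(Q)$-fixed vectors in $L^2(\CX)$. Let $\|F\|_{(j)}$ be the sum of the $L^2$-norms of $XF$, over the monomials $X$ of degree at most $j$ in $X_0,X_\pm$. The resolvent and $\mathrm{pr}_\sigma$ preserve $\mathscr S_Q$ and commute with these $X$. So the statements above also hold on $\mathscr S_Q$ for the norms $\|\cdot\|_{(j)}$, with bounds independent of $Q$.

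\subsection{Whittaker Functions}
For $F\in\mathscr S_Q$ define
\[
W_F(g)=\int_{\BQ\backslash\BA}F(u_yg)\psi(ny)\,dy,\qquad V_F(\tau)=\tau^{-1}W_F(d_\tau).
\]

\begin{lem}\label{lem: Sobolev}
For $F\in\mathscr S_Q$ and $0<\tau\leq1$ we have $W_F(d_\tau)\ll Q^2\|F\|_{(2)}$.
\end{lem}

\begin{proof}
Put $\widetilde F(g)=\big(\int_K|F(g\kappa)|^2d\kappa\big)^{1/2}$. This is a function on $\CX/K=\SL_2(\BZ)\backslash\SL_2(\BR)$. Since $[K:K(Q)]\leq Q^4$, and $[0,1)\times\widehat\BZ$ is a fundamental domain for $\BQ\backslash\BA$, we have
\[
|W_F(g)|^2\leq Q^4\int_0^1\widetilde F(u_yg)^2dy,\qquad g\in\SL_2(\BR).
\]
The set of $u_yd_t\theta$ with $0\leq y\leq1$, $\tau/2\leq t\leq2\tau$ and $\theta\in\mathrm{SO}(2)$ covers each point of $\CX/K$ at most $O(\tau^{-2})$ times \cite[Lemma 2.10]{Iwaniec}. The Haar measure is $t^{-2}dy\,\dx t\,d\theta$. Therefore
\[
\int_{\mathrm{SO}(2)}\int_{1/2}^2|W_F(d_{\tau t}\theta)|^2\dx t\,d\theta\ll Q^4\|F\|_{(0)}^2.
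\]
As $|W_F(d_\tau u_yd_t\theta)|=|W_F(d_{\tau t}\theta)|$, this bounds the $L^2$-norm of $g\mapsto W_F(d_\tau g)$ on a fixed neighbourhood of $1$ in $\SL_2(\BR)$. Apply the same bound to the derivatives of $F$, and use Sobolev's lemma in dimension $3$.
\end{proof}

For $\Re s>-1$ we may now define a linear form on $\mathscr S_Q$ by
\[
\Lambda_s(F)=V_F'(1)-sV_F(1)+8\pi in\int_0^1V_{X_-F}(\tau)\tau^{s+2}\dx\tau.
\]
By Lemma \ref{lem: Sobolev} this is a holomorphic family of $\|\cdot\|_{(3)}$-bounded forms, and
\begin{equation}\label{eq: bound for Lambda}
\Lambda_s(F)\ll(1+|s|)Q^2\|F\|_{(3)},\qquad\Re s\geq0.
\end{equation}

\begin{lem}\label{lem: resolvent}
For $F\in\mathscr S_Q$ and $\Re s>1$,
\[
\int_0^1V_{(\Omega-s^2)F}(\tau)\tau^s\dx\tau=\Lambda_s(F).
\]
\end{lem}

\begin{proof}
We have $W_{X_0F}(d_\tau)=\tau\partial_\tau W_F(d_\tau)$ and $W_{X_+F}(d_\tau)=2\pi in\tau^2W_F(d_\tau)$. Hence
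\[
V_{\Omega F}=(\tau\partial_\tau)^2V_F+8\pi in\tau^2V_{X_-F}.
\]
Integrate by parts twice. The boundary terms at $0$ vanish, because $V_F$ and $\tau V_F'$ are $O(\tau^{-1})$ by Lemma \ref{lem: Sobolev}.
\end{proof}

\section{Kloosterman Sums, Poincar\'e Series and the Residue Formula}

\subsection{Kloosterman Sums}
For a positive integer $q$, let $M_q$ be the set of $h\in G(\BA_f)$ with entries in $\widehat\BZ$ and $\det h\in q\widehat\BZ^\times$. A {\it test function of type} $(q,Q)$ is a right $K(Q)$-invariant function $\phi=\otimes_p\phi_p$ supported on $M_q$, with $\phi_p=\one_{K_p}$ for almost all $p$. We attach to it
\[
S_\phi(c)=\int_{\BA_f}\int_{\BA_f}\phi\big(u^-_x\diag(c,q/c)u_y\big)\psi_f(mx+ny)\,dx\,dy,\qquad Z_\phi(s)=\sum_{c\geq1}\frac{S_\phi(c)}{c^{1+s}}.
\]
On the support of the integrand, $cx$ and $cy$ are integral and $(cx)(cy)\equiv-q\pmod c$. This congruence has at most $qc$ solutions modulo $c$, so
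\begin{equation}\label{eq: trivial}
|S_\phi(c)|\leq qc\|\phi\|_\infty.
\end{equation}

Given $\bc'$, put $q=c_{k-1}c_{k+1}$ and $D=\prod_{j\neq k}c_j$. Let $\mu(h)$ be the matrix obtained from $\bc^*$ on replacing the $2\times2$ block in rows and columns $k,k+1$ by $h/c_{k-1}$. It does not depend on $c_k$. Let $R=\{v\in U:v_{k,k+1}=0\}$, and let $R^-$ be its transpose. For $h\in M_q$ define
\begin{equation}\label{eq: def of phi}
\phi_{\bc'}(h)=\iint\psi_f\Big(\sum_{i\neq k}\big(m_iv^-_{i+1,i}+n_iv_{i,i+1}\big)\Big)\,dv^-dv,
\end{equation}
the integral being over those $v^-\in R^-(\BA_f)$ and $v\in R(\BA_f)$ for which $v^-\mu(h)v$ has entries in $\widehat\BZ$. Outside $M_q$ put $\phi_{\bc'}=0$.

\begin{lem}\label{lem: descent}
$\phi_{\bc'}$ is a test function of type $(q,D^3)$, with $\|\phi_{\bc'}\|_\infty\leq D^{r^2}$, and
\[
Kl(\bm,\bn;\bc)=S_{\phi_{\bc'}}(c_k).
\]
\end{lem}

\begin{proof}
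Since $U(\BQ)/U(\BZ)=U(\BA_f)/U(\widehat\BZ)$, the Kloosterman sum is an integral over $U^-(\BA_f)\times U(\BA_f)$. Write $u^-=v^-u^-_x$ and $u=u_yv$, with $G$ embedded in the block $k,k+1$. Then
\[
u^-\bc^*u=v^-\mu(h)v,\qquad h=u^-_x\diag(c_k,q/c_k)u_y.
\]
The entries of $h$ are $k\times k$ minors of $v^-\mu(h)v$, so integrality of the latter forces $h\in M_q$. The identity follows by Fubini's theorem.

Now let $h\in M_q$ and suppose that $v^-\mu(h)v$ is integral. For $j\neq k$, the minors of its first $j$ rows are those of $v$ multiplied by an element of $c_j\widehat\BZ^\times$. An entry of $v$ in row $i\neq k$ is a minor of its first $i$ rows. Since $v_{k,k+1}=0$, an entry in row $k$ is, up to sign, a minor of its first $k+1$ rows. Hence $Dv$ is integral, and likewise $Dv^-$. This gives the bound. It also shows that the domain of integration is unchanged when $h$ is altered modulo $D^3$. The factorization over $p$ is clear, and the factor at $p\nmid D$ is $\one_{K_p}$.
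\end{proof}

\subsection{Poincar\'e Series}
Let $\nu\in C_c^\infty\big((\frac12,2)\big)$ and $\eta\in C_c^\infty(\BR)$, and put
\[
\widetilde\nu(s)=\int_0^\infty\nu(t)t^s\dx t,\qquad\widehat\eta(z)=\int_\BR\eta(y)e(-yz)\,dy.
\]
We fix $\eta$ with $\widehat\eta(0)=1$ and $\widehat\eta(z)\neq0$ for $|z|\leq|n|$. Implied constants may depend on $\nu$ and $\eta$. Following \cite{CPS,Qi}, define a smooth function on $G(\BR)$ by
\[
f_\infty(z\,u^-_xd_tu_y)=e(mx)\nu(t)\eta(y),\qquad z\in Z_+,\ t>0,
\]
and by $f_\infty=0$ elsewhere. For a test function $\phi$ of type $(q,Q)$, set
\[
f(g)=f_\infty(g_\infty)\int_{\BA_f}\phi(u^-_xg_f)\psi_f(mx)\,dx,\qquad P(g)=\sum_{\gamma\in U_2^-(\BQ)\backslash G(\BQ)}f(\gamma g).
\]
We have $f(u^-_xg)=\psi(-mx)f(g)$, and $f$ has compact support modulo $Z_+U_2^-(\BA)$. So $P$ is smooth and compactly supported on $\CX$, and lies in $\mathscr S_Q$.

The set $M_q$ is a union of at most $q^2$ cosets $Kh$. Thus $|P|$ is at most $\|\phi\|_\infty$ times a sum of at most $q^2$ right translates of one fixed function, namely the series formed with $|f_\infty|$ and $\one_K$ in absolute value. The same applies to the derivatives of $P$. Hence
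\begin{equation}\label{eq: norm of P}
\|P\|_{(3)}\ll q^2\|\phi\|_\infty.
\end{equation}

\subsection{The Geometric Side}

\begin{lem}\label{lem: geometric}
We have
\[
V_P(\tau)=\tau\,\widehat\eta(n\tau^2)\sum_{c\geq1}S_\phi(c)\,\nu\big(c\tau/\sqrt q\big).
\]
\end{lem}

\begin{proof}
By the support of $f$, only those $\gamma$ with determinant $q$ and upper left entry a positive integer $c$ contribute to $W_P(d_\tau)$. Modulo $U_2^-(\BQ)$ these are the matrices $\diag(c,q/c)u_y$ with $y\in\BQ$. After unfolding, the finite places give $S_\phi(c)$. The real place gives
\[
\int_\BR f_\infty\big(d_{c\tau/\sqrt q}\,u_{y/\tau^2}\big)e(-ny)\,dy=\nu\big(c\tau/\sqrt q\big)\tau^2\widehat\eta(n\tau^2).\qedhere
\]
\end{proof}

\subsection{The Spectral Side}\label{sec: spectral side}
Let $\sigma\in I$ and $\pi=\otimes_v\pi_v\in\Pi(\sigma)$, with central character $\omega=\prod_v\omega_v$. We realize $\pi_v$ in its Whittaker model, with $W(u_yg)=\psi_v(-ny)W(g)$, or in its Kirillov model $y\mapsto W(\underline y)$. The invariant inner product $\langle\cdot,\cdot\rangle_v$ is a multiple of that of $L^2(\BQ_v^\times,\dx y)$. We take the multiple to be $1$ at $v=\infty$. For almost all $p$ we choose it so that the spherical vector with $W(1)=1$ has norm $1$. Put
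\[
W^-(g)=W\big(\underline{m/n}\;wg\big).
\]

\subsubsection{Bessel functions}
We need the real kernel formula (\cite[Theorem 4.1]{CPS}; for all central characters and the explicit kernels, see \cite{BaMa} and \cite[\S 18]{Qi-Bessel}). If $W(\underline z)$ lies in $C_c^\infty(\BR^\times)$, which is a subspace of the Kirillov model, then
\begin{equation}\label{eq: kernel}
W(\underline y\,w)=\int_{\BR^\times}\omega_\infty(z)^{-1}\CJ(yz)W(\underline z)\,\dx z.
\end{equation}
On each half-line, $|y|^{-1/2}\CJ(y)$ is a nonzero multiple of one of the classical Bessel functions $J_\sigma-J_{-\sigma}$, $J_\sigma+J_{-\sigma}$ or $K_\sigma$, evaluated at $4\pi|n|\sqrt{|y|}$. As $\sigma\notin\BZ$, their power series give, on each half-line,
\begin{equation}\label{eq: Bessel at 0}
\overline{\CJ(y)}=b_+|y|^{(1+\sigma)/2}+b_-|y|^{(1-\sigma)/2}+O\big(|y|^{(3-\Re\sigma)/2}\big),\qquad b_+b_-\neq0,
\end{equation}
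as $y\to0$. Here we have used that $\overline\sigma=\pm\sigma$.

\subsubsection{The constants $B_\pi(\phi)$}
For each prime $p$, admissibility provides a unique vector $P_p\in\pi_p$ with
\begin{equation}\label{eq: def of Pp}
\langle P_p,W\rangle_p=\int_{G(\BQ_p)}\phi_p(g)\overline{W^-(g)}\,dg\qquad\text{for all }W\in\pi_p.
\end{equation}
The local Bessel distribution is $B_{\pi_p}(\phi_p)=P_p(1)$. It equals $1$ for almost all $p$, and we put $B_\pi(\phi)=\prod_pB_{\pi_p}(\phi_p)$.

Let $T_p$ be the characteristic function of the matrices over $\BZ_p$ with determinant in $p\BZ_p^\times$. If $\pi_p$ is ramified, then $B_{\pi_p}$ vanishes on $\one_{K_p}$ and on $T_p$. If $\pi_p$ is unramified, then $P_p$ is spherical for both functions, and the formula for the spherical Whittaker function gives
\begin{equation}\label{eq: unramified}
\begin{split}
B_{\pi_p}(\one_{K_p})&\propto\lambda_\pi\big(p^{\ord_pn}\big)\overline{\lambda_\pi\big(p^{\ord_pm}\big)},\\
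B_{\pi_p}(T_p)&=p^{1/2}\,\overline{\lambda_\pi(p)}\,B_{\pi_p}(\one_{K_p}).
\end{split}
\end{equation}

\subsubsection{The projection of the Poincar\'e series}

\begin{lem}\label{lem: spectral}
Let $P_\pi$ be the projection of $P$ onto $\pi\in\Pi(\sigma)$. Then
\[
-\frac{\Lambda_\sigma(P_\pi)}{2\sigma}=\kappa_\pi\,\widetilde\nu(1+\sigma)B_\pi(\phi),
\]
where $\kappa_\pi\neq0$ is independent of $\phi$, $\nu$ and $\eta$.
\end{lem}

\begin{proof}
For a smooth vector $F\in\pi$, left invariance under $\underline{m/n}\,w\in G(\BQ)$ shows that $\int_{\BQ\backslash\BA}F(u_x^-g)\psi(mx)\,dx=W_F^-(g)$. Unfolding therefore gives
\[
(P_\pi,F)=(P,F)=\int_{Z_+U_2^-(\BA)\backslash G(\BA)}f(g)\overline{W_F^-(g)}\,dg.
\]
When $W_F$ is a pure tensor, this integral is a product whose factors at the primes are those in \eqref{eq: def of Pp}. Take the real component $W$ as in \eqref{eq: kernel}. Then
\[
W^-(d_tu_y)=\int_{\BR^\times}\omega_\infty(z)^{-1}\CJ\Big(\frac{mz}{nt^2}\Big)e(nzy)W(\underline z)\,\dx z.
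\]
In the coordinates $d_tu_y$ the invariant measure is $t^2\dx t\,dy$. So the real factor equals $\int_{\BR^\times}P_\infty(z)\overline{W(\underline z)}\,\dx z$, with
\begin{equation}\label{eq: P infinity}
P_\infty(z)=\omega_\infty(z)\widehat\eta(nz)\int_0^\infty\nu(t)\,\overline{\CJ\Big(\frac{mz}{nt^2}\Big)}\,t^2\dx t.
\end{equation}
The Petersson product on $\pi$ is a positive multiple of the product of the local inner products, and $C_c^\infty(\BR^\times)$ is dense in $L^2(\BR^\times,\dx z)$. It follows that
\begin{equation}\label{eq: W of projection}
W_{P_\pi}(\underline z\,g_f)=C_\pi P_\infty(z)\prod_pP_p(g_p),\qquad z\in\BR^\times,\ g_f\in G(\BA_f),
\end{equation}
with $C_\pi>0$ independent of $\phi,\nu,\eta$. Take $z=\tau^2$ and $g_f=1$, and insert \eqref{eq: Bessel at 0}. We obtain
\[
V_{P_\pi}(\tau)=B_\pi(\phi)\big\{\kappa_\pi\widetilde\nu(1+\sigma)\tau^{-\sigma}+\kappa'_\pi\widetilde\nu(1-\sigma)\tau^\sigma+O(\tau^{2-\Re\sigma})\big\},
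\]
with $\kappa_\pi=C_\pi b_-|m/n|^{(1-\sigma)/2}\neq0$. By Lemma \ref{lem: resolvent},
\begin{equation}\label{eq: eigenvector}
\int_0^1V_{P_\pi}(\tau)\tau^s\dx\tau=\frac{\Lambda_s(P_\pi)}{\sigma^2-s^2},\qquad\Re s>1.
\end{equation}
Both sides continue meromorphically to $\Re s>-1$. Comparing the residues at $s=\sigma$ proves the lemma.
\end{proof}

\subsection{The Residue Formula}

\begin{thm}\label{thm: residue}
Let $\phi$ be a test function of type $(q,Q)$. Then $Z_\phi(s)$ is holomorphic for $\Re s>0$, $s\notin\CE$. On each compact subset of this domain it is $O(q^3Q^2\|\phi\|_\infty)$, uniformly in $q$, $Q$ and $\phi$. For each $\sigma\in I$, the same bound holds for $(s-\sigma)Z_\phi(s)$ on the path defining $\Res_\sigma$, with $0<\epsilon\leq1$, and
\begin{equation}\label{eq: residue}
\Res_\sigma Z_\phi=q^{-(1+\sigma)/2}\sum_{\pi\in\Pi(\sigma)}\kappa_\pi B_\pi(\phi).
\end{equation}
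The sum has only finitely many nonzero terms.
\end{thm}

\begin{proof}
For $\Re s>1$ we use \eqref{eq: trivial}. It remains to treat a rectangle $0\leq\Re s\leq\frac32$, $|\Im s|\leq T$, with $T\geq1$ arbitrary. Choose $\nu\geq0$ so concentrated near $1$ that $\widetilde\nu(1+s)$ has no zero there.

Divide the identity in Lemma \ref{lem: geometric} by $\widehat\eta(n\tau^2)$ for $\tau\leq1$, and take Mellin transforms. For $\Re s>1$ we find
\[
q^{(1+s)/2}\widetilde\nu(1+s)Z_\phi(s)=\int_0^1V_P(\tau)\tau^s\dx\tau+E(s),
\]
where
\[
E(s)=\int_0^1\Big(\frac1{\widehat\eta(n\tau^2)}-1\Big)V_P(\tau)\tau^s\dx\tau+\int_1^\infty\sum_cS_\phi(c)\nu\big(c\tau/\sqrt q\big)\tau^{1+s}\dx\tau.
\]
The bracket is $O(\tau^2)$, and $c\tau\leq2\sqrt q$ in the second integral. By Lemma \ref{lem: Sobolev}, \eqref{eq: trivial} and \eqref{eq: norm of P}, $E(s)$ is holomorphic for $\Re s>-1$ and is $O(q^3Q^2\|\phi\|_\infty)$ in the rectangle. For nonreal $s$ with $\Re s>1$, Lemma \ref{lem: resolvent} applied to $F=(\Omega-s^2)^{-1}P$ yields
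\begin{equation}\label{eq: Kloosterman-spectral}
q^{(1+s)/2}\widetilde\nu(1+s)Z_\phi(s)=\Lambda_s\big((\Omega-s^2)^{-1}P\big)+E(s).
\end{equation}
Together with \S\ref{sec: Casimir}, \eqref{eq: bound for Lambda} and \eqref{eq: norm of P}, this gives the continuation and both bounds, except near $s=1$. Formula \eqref{eq: residue} follows from \eqref{eq: strong limit} and Lemma \ref{lem: spectral}.

At $s=1$ there is at most a simple pole. Its residue is a multiple of $\sum_\pi\Lambda_1(P_\pi)$, the sum being over finitely many discrete constituents on which $\Omega=1$. For each of these, $W_{P_\pi}(d_\tau)$ lies in $L^2(\dx\tau)$, since it is zero or belongs to a unitary Kirillov model. By the Cauchy-Schwarz inequality, the left side of \eqref{eq: eigenvector}, now with $\sigma=1$, is $O((s-1)^{-1/2})$ as $s\to1+$. Hence $\Lambda_1(P_\pi)=0$ and there is no pole. The bound near $s=1$ follows from the maximum principle.
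\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm: main} (1)}]
By Lemma \ref{lem: descent},
\[
Z(\bs)=\sum_{\bc'}Z_{\phi_{\bc'}}(s_k)\prod_{j\neq k}c_j^{-1-s_j}.
\]
For $\phi=\phi_{\bc'}$ we have $q^3Q^2\|\phi\|_\infty\leq D^A$. So the series converges locally uniformly on $\mathcal D_k$. By dominated convergence,
\begin{equation}\label{eq: residue series}
\Res_\sigma Z=\sum_{\bc'}\Res_\sigma Z_{\phi_{\bc'}}\prod_{j\neq k}c_j^{-1-s_j},
\end{equation}
with absolute convergence for $\Re s_j>A$. If $\sigma\notin\Sigma$, every term is zero by \eqref{eq: residue}.
\end{proof}

\section{Explicit Residues - the Natural Boundary}

By the uniqueness of the coefficients of a Dirichlet series, \eqref{eq: residue series} shows that $\sigma$ is a pole as soon as $\Res_\sigma Z_\phi\neq0$ for one linear combination $\phi$ of functions $\phi_{\bc'}$ with a common $q$. We now construct such combinations.

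\subsection{ }\label{sec: local}
Fix a prime $p$. Let $M$ be a nonsingular $i\times i$ matrix over $\BZ_p$, and let $\alpha\in\BQ_p^\times$. For a row vector $x$ and a column vector $y$, put
\[
M_{x,y}=\begin{pmatrix}1&\\x&1\end{pmatrix}\begin{pmatrix}M&\\&\alpha\end{pmatrix}\begin{pmatrix}1&y\\&1\end{pmatrix}=\begin{pmatrix}M&My\\xM&xMy+\alpha\end{pmatrix}.
\]
This matrix is integral precisely when the class of $(x,y)$ belongs to
\[
\mathcal Y(M,\alpha)=\big\{(x,y)\in(\BZ_p^iM^{-1}/\BZ_p^i)\times(M^{-1}\BZ_p^i/\BZ_p^i):\ xMy+\alpha\in\BZ_p\big\}.
\]
Both quotient groups have order $p^{\ord_p\det M}$, and $xMy$ is a perfect pairing between them with values in $\BQ_p/\BZ_p$. For integers $m',n'$ define
\[
\Theta(M,\alpha;m',n')=\sum_{(x,y)\in\mathcal Y(M,\alpha)}\psi_p(m'x_i+n'y_i).
\]

Suppose that $k\leq r-3$. Take $c_{k+1}=q$, $c_{k+2}=q'$, and all other entries of $\bc'$ equal to $1$. Write $m',n'$ for $m_{k+1},n_{k+1}$, and $m'',n''$ for $m_{k+2},n_{k+2}$. If a leading principal minor of an integral matrix is a unit, then the three factors of the corresponding block Gauss decomposition are integral. Hence only the block in rows and columns $k,\dots,k+3$ matters in \eqref{eq: def of phi}. Adding its last two rows and columns one at a time, we see that the factor of $\phi_{\bc'}$ at $p$ is
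\begin{equation}\label{eq: local phi}
\phi_p(h)=\sum_{(x,y)\in\mathcal Y(h,\,q'/q)}\psi_p(m'x_2+n'y_2)\,\Theta(h_{x,y},1/q';m'',n''),
\end{equation}
for integral $h$ with $\det h\in q\BZ_p^\times$.

Let $T_p'$ and $T_p''$ be the restrictions of $T_p$ to the matrices whose first row, respectively first column, is divisible by $p$. Next, let $1\leq b<a$, and let $\chi$ be a character of $\BQ_p^\times$ of conductor $p^b$ with $\chi(p)=1$. Define
\[
\phi_{a,\chi}\big(u_x\diag(p^at_1,t_2)u^-_y\big)=\chi(t_1)\overline\chi(xy)
\]
for $t_1,t_2\in\BZ_p^\times$ and $\ord_px=\ord_py=a-b$, and put $\phi_{a,\chi}=0$ elsewhere.

\begin{lem}\label{lem: local}
Let $\phi_p$ be given by \eqref{eq: local phi}.
\begin{itemize}
\item[(1)] If $p\nmid q$ and $p\,\|\,q'$, then $\phi_p\propto\one_{K_p}$.
\item[(2)] If $p\,\|\,q$, $p\,\|\,q'$ and $p\nmid m'n'm''n''$, then $\phi_p=(p+1)T_p-pT_p'-pT_p''$.
\item[(3)] If $p^a\,\|\,q$ and $p\nmid q'm'n'$, then $\phi_p(h)=\Theta(h,q'/q;m',n')$. Summing over the reduced classes $q'$ modulo $p^a$, we have, for $\chi$ as above,
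\[
\sum_{q'}\chi(q')\,\Theta(h,q'/q;m',n')\propto\phi_{a,\chi}(h).
\]
\end{itemize}
\end{lem}

\begin{proof}
(1) Here $h\in K_p$, so only $x=y=0$ occurs and $h_{0,0}=\diag(h,q'/q)$. The inner sum is independent of $h$ and consists of $p-1$ roots of unity of order dividing $p$. It is congruent to $-1$ modulo $1-e(1/p)$, and so is not zero.

(2) Now $\alpha=q'/q$ is a unit, and all the quotient groups have order $p$. Thus $(x,y)\in\mathcal Y(h,\alpha)$ if and only if $x=0$ or $y=0$. The inner sum has $p-1$ terms, and each of its two variables runs once through the nonzero elements of its group. The last column of $h_{x,y}^{-1}$ is $\alpha^{-1}\binom{-y}{1}$, and the last row is $\alpha^{-1}(-x,1)$. So the character in the inner row variable is trivial exactly when $y=0$, and the character in the inner column variable is trivial exactly when $x=0$. The inner sum is therefore $p-1$ if $x=y=0$, and $-1$ otherwise. This gives
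\[
\phi_p(h)=p-1-\sum_{x\neq0}\psi_p(m'x_2)-\sum_{y\neq0}\psi_p(n'y_2).
\]
The second column of $h^{-1}$ has the entries $-h_{12}/\det h$ and $h_{11}/\det h$, so the first sum equals $pT_p'(h)-1$. Similarly the second equals $pT_p''(h)-1$.

(3) The inner sum in \eqref{eq: local phi} is $1$, because $\det h_{x,y}$ is a unit. The sum over $q'$ equals $\chi(-q)$ times
\[
\sum_{x,y:\ \ord_p(xhy)=-a}\chi(xhy)\psi_p(m'x_2+n'y_2).
\]
This is empty unless both groups are cyclic, that is, unless some entry of $h$ is a unit. In that case let $x^0,y^0$ be generators. The sum becomes
\begin{equation}\label{eq: Gauss}
\chi(x^0hy^0)\,g(m'x^0_2)\,g(n'y^0_2),\qquad g(z)=\sum_{t\in(\BZ/p^a\BZ)^\times}\chi(t)\psi_p(tz).
\end{equation}
The Gauss sum $g(z)$ vanishes unless $\ord_pz=-b$, and on that set $g(z)\propto\overline\chi(z)$. So \eqref{eq: Gauss} is nonzero only if both ideals $(h_{11},h_{12})$ and $(h_{11},h_{21})$ equal $p^{a-b}\BZ_p$. Then $h_{22}$ must be the unit entry. From $h_{11}h_{22}=\det h+h_{12}h_{21}$ we get $\ord_ph_{11}>a-b$, and hence $\ord_ph_{12}=\ord_ph_{21}=a-b$. These conditions on $h_{22},h_{12},h_{21}$ describe the support of $\phi_{a,\chi}$.

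On this support we may take $x^0$ and $y^0$ to be the first row and the first column of $h^{-1}$. Then $x^0hy^0=h_{22}/\det h$, $x_2^0=-h_{12}/\det h$ and $y_2^0=-h_{21}/\det h$. So \eqref{eq: Gauss} is a fixed nonzero multiple of
\[
\chi\Big(\frac{h_{22}\det h}{h_{12}h_{21}}\Big)=\phi_{a,\chi}(h).\qedhere
\]
\end{proof}

The function $T_p'$ is left invariant under $u^-_{1/p}$, and $T_p''$ is right invariant under $u_{1/p}$. If $p\nmid mn$, translating $x$ or $y$ by $1/p$ shows that they contribute nothing to $S_\phi(c)$. Thus, as far as $Z_\phi$ is concerned, the function in Lemma \ref{lem: local} (2) {\it is the Hecke operator} $(p+1)T_p$.

\subsection{ }
Like $f_\infty$, the function $\phi_{a,\chi}$ is a product in Bruhat coordinates. Its Bessel distribution can again be computed from the action of $w$ on the Kirillov model.

\begin{lem}\label{lem: ramified}
Let $p\nmid mn$. Suppose that $L(s,\pi_p)=L(s,\widetilde\pi_p)=1$, and that $\pi_p$ and $\omega_p$ have conductors $p^a$ and $p^b$ with $1\leq b<a$. Let $\chi=\omega_p$ on $\BZ_p^\times$. For $\phi_p=\phi_{a,\chi}$, the vector $P_p$ is a nonzero multiple of $\one_{\BZ_p^\times}$ in the Kirillov model. In particular $B_{\pi_p}(\phi_{a,\chi})\neq0$.
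\end{lem}

\begin{proof}
In the Kirillov model let $\xi_j=\one_{p^j\BZ_p^\times}$ and $\xi_j^*=\chi\xi_j$. The vector $\pi_p(w)\xi_0$ transforms by $\chi$ under $\BZ_p^\times$. By the local functional equation \cite[Theorem 2.18]{JL},
\[
\int_{\BQ_p^\times}\big(\pi_p(w)\xi_0\big)(y)\,\omega_p(y)^{-1}|y|^{1/2-s}\dx y\propto p^{a(1/2-s)},
\]
since both $L$-factors are trivial. Hence $\pi_p(w)\xi_0\propto\xi^*_{-a}$. Translating by the torus and using $w^2=1$, we get
\begin{equation}\label{eq: Weyl}
\pi_p(w)\xi_j\propto\xi^*_{-a-j},\qquad\pi_p(w)\xi_j^*\propto\xi_{-a-j}.
\end{equation}

The operator $\mathsf A=\int_{\ord_px=a-b}\chi(x)\pi_p(u_x)\,dx$ is multiplication by a Gauss integral, which is a nonzero multiple of $\overline\chi\,\xi_{-a}$. The operator
\[
\mathsf E=\int_{\BZ_p^\times}\int_{\BZ_p^\times}\overline\chi(t_1)\pi_p(\diag(t_1,t_2))\,\dx t_1\dx t_2
\]
is the orthogonal projection onto the span of the $\xi_j^*$. The Haar measure has constant density in the coordinates defining $\phi_{a,\chi}$, and $u_y^-=wu_yw$. Therefore
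\[
\pi_p\big(\overline{\phi_{a,\chi}}\big)\propto\mathsf A\,\pi_p\big(\underline{p^a}\big)\,\mathsf E\;\pi_p(w)\,\mathsf A\,\pi_p(w).
\]
As $\pi_p(\underline{p^a})\xi_j^*=\xi_{j-a}^*$, we have $\mathsf A\pi_p(\underline{p^a})\mathsf E\,\xi\propto\langle\xi,\xi_0^*\rangle_p\,\xi_{-a}$. By \eqref{eq: Weyl}, applying $\pi_p(w)$, $\mathsf A^*$ and $\pi_p(w)$ in turn to $\xi_0^*$ gives nonzero multiples of $\xi_{-a}$, $\xi_{-a}^*$ and $\xi_0$. Consequently
\[
\pi_p\big(\overline{\phi_{a,\chi}}\big)W\propto\langle W,\xi_0\rangle_p\,\xi_{-a}.
\]
The right side of \eqref{eq: def of Pp} is the conjugate of $\big(\pi_p(\overline{\phi_{a,\chi}})W\big)^-(1)$. Finally,
\[
\xi_{-a}^-(1)=\big(\pi_p(w)\xi_{-a}\big)(m/n)\propto\xi_0^*(m/n)\neq0.
\]
So $\langle P_p,W\rangle_p\propto\langle\xi_0,W\rangle_p$, as claimed.
\end{proof}

\subsection{ }\label{sec: isolate}
We now prove the first assertion of Theorem \ref{thm: main} (2). The inverse transpose, followed by conjugation by the antidiagonal permutation matrix, reverses the order of the $c_i$, $m_i$ and $n_i$, up to the signs of the indices. It replaces $k$ by $r-k$, so we may assume that $k\leq r-3$.

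Let $\sigma\in\Sigma_k(\bm,\bn)$, let $\pi$ be as in the definition of this set, and let $S$ be its set of ramified primes. Twist $\pi$ by an even Dirichlet character of conductor $\prod_{p\in S}p^l$, with $l$ large. This changes neither $\sigma$ nor the assumptions on $\pi$. For $p\in S$, both local $L$-factors are now $1$, the conductor exponent of $\pi_p$ is $a_p=2l$ (see \cite[Proposition 3.8]{JL}), and that of $\omega_p$ is $l$ or $l-1$. So Lemma \ref{lem: ramified} applies, with a character $\chi_p$.

Put $q_0=\prod_{p\in S}p^{a_p}$. For squarefree $L$ coprime to $q_0N$, define
\[
\phi^{(L)}=\bigotimes_{p\in S}\phi_{a_p,\chi_p}\otimes\bigotimes_{p\mid L}T_p\otimes\bigotimes_{p\nmid q_0L}\one_{K_p}.
\]
It is supported on $M_{q_0L}$.

\begin{lem}\label{lem: isolate}
There is such an $L$ with $\Res_\sigma Z_{\phi^{(L)}}\neq0$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{eq: unramified} and \eqref{eq: residue},
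\begin{equation}\label{eq: relation}
\sum_{\pi'}\kappa_{\pi'}B_{\pi'}\big(\phi^{(1)}\big)\overline{\lambda_{\pi'}(L)}=0\qquad\text{for all such }L,
\end{equation}
where $\pi'$ runs over the finite set of members of $\Pi(\sigma)$ with $B_{\pi'}(\phi^{(1)})\neq0$. This set contains $\pi$, by \eqref{eq: unramified} and Lemma \ref{lem: ramified}.

If $\pi'\neq\pi$, then $\lambda_{\pi'}(p)\neq\lambda_\pi(p)$ for infinitely many $p$. Indeed, otherwise the logarithms of the partial Rankin-Selberg $L$-functions of $\pi\times\widetilde\pi'$ and $\pi\times\widetilde\pi$ would differ by a series over higher prime powers. That series converges near $s=1$ by the bounds of \cite{KS}. Both functions would then have a pole at $s=1$, which forces $\pi'=\pi$ by \cite{JS} and multiplicity one.

Choose distinct primes $p_{\pi'}\nmid q_0N$ with $\lambda_{\pi'}(p_{\pi'})\neq\lambda_\pi(p_{\pi'})$, one for each $\pi'\neq\pi$ in \eqref{eq: relation}. The function
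\[
\varrho\longmapsto\prod_{\pi'\neq\pi}\big(\overline{\lambda_\varrho(p_{\pi'})}-\overline{\lambda_{\pi'}(p_{\pi'})}\big)
\]
is a linear combination of the functions $\varrho\mapsto\overline{\lambda_\varrho(L)}$. It vanishes at each $\pi'\neq\pi$ but not at $\pi$. Hence $\kappa_\pi B_\pi(\phi^{(1)})=0$, a contradiction.
\end{proof}

With this $L$, take $q=q_0L$ and $q'=L\ell$ in \S\ref{sec: local}. Here $\ell$ runs over a set of odd primes not dividing $q$, with one in each reduced class modulo $q_0$; such primes exist by Dirichlet's theorem. By Lemma \ref{lem: local} (1), the factor of $\phi_{\bc'}$ at $\ell$ is $\beta_\ell\one_{K_\ell}$ with $\beta_\ell\neq0$. Form
\begin{equation}\label{eq: combination}
\phi=\sum_\ell\beta_\ell^{-1}\Big(\prod_{p\in S}\chi_p(L\ell)\Big)\phi_{\bc'}.
\end{equation}
By the Chinese remainder theorem, Lemma \ref{lem: local} (2), (3) and the observation following that lemma, we have $Z_\phi\propto Z_{\phi^{(L)}}$. Thus $\Res_\sigma Z_\phi\neq0$, and $\sigma$ is a pole of $Z$.

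\subsection{ }
A dense supply of poles is provided by the dihedral forms of Maa\ss\ \cite{Maass}.

\begin{lem}\label{lem: dense}
The closure of $\Sigma_k(\bm,\bn)$ contains $i\BR$.
\end{lem}

\begin{proof}
Choose a real quadratic field in which all primes dividing $N$ split. Let $x\mapsto x'$ be its conjugation and $\varepsilon>1$ its fundamental unit. Let $t$ be a nonzero rational multiple of $\pi/\log\varepsilon$. The character $x\mapsto|x/x'|^{it}$ has finite order on the units. By Chevalley's theorem \cite{Chevalley}, it is trivial on the units congruent to $1$ modulo some ideal $\mathfrak f$ coprime to $N$. It is therefore the infinite component of a unitary Hecke character $\xi$ unramified outside $\mathfrak f$.

As $t\neq0$, the character $\xi$ differs from its conjugate, so its automorphic induction $\pi_\xi$ is cuspidal \cite[\S 12]{JL}. The real component of $\pi_\xi$ is induced from $(|\cdot|^{it},|\cdot|^{-it})$, and hence $\pi_\xi\in\Pi(2it)$.

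Let $p\mid N$ and $(p)=\mathfrak p\mathfrak p'$. Then $\pi_\xi$ is unramified at $p$, with Satake parameters $\xi(\mathfrak p)$ and $\xi(\mathfrak p')$. If $\lambda_{\pi_\xi}(p^j)=0$ for some $j$, then their ratio is a root of unity. Write a power of $\mathfrak p$ as $(\varpi)$ with $\varpi\equiv1\pmod{\mathfrak f\mathfrak f'}$. It follows that $|\varpi/\varpi'|^{2it}$ is a root of unity, so that $\log|\varpi/\varpi'|\in\BQ\log\varepsilon$. Then $\varpi/\varpi'$ is a unit, which contradicts $\mathfrak p\neq\mathfrak p'$. Hence $2it\in\Sigma_k(\bm,\bn)$, and these points are dense in $i\BR$.
\end{proof}

\subsection{ }
We can now complete the proofs.

\begin{proof}[Proof of Theorem {\rm\ref{thm: main} (2)}]
Only the last assertion remains. Suppose that $Z$ continues meromorphically to a neighbourhood of a point with $\Re s_k=0$ and $\Re s_j>A$ for $j\neq k$. The polar set has real codimension two, so it contains no open piece of the hyperplane $\Re s_k=0$. After moving the point within this hyperplane, we may thus assume that $Z$ is holomorphic on a polydisc $\Delta\times\Delta'$ about it, where $s_k\in\Delta$ and $\bs'\in\Delta'$. For every $\sigma\in\Delta\cap I$ on the imaginary axis, $\Res_\sigma Z$ then vanishes on $\Delta'$, and hence identically. This contradicts \S\ref{sec: isolate} and Lemma \ref{lem: dense}.
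\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm: main} (3)}]
By symmetry let $k=1$. Given $\sigma\in\Sigma$, choose $\pi$, $q_0$ and $L$ as in Lemma \ref{lem: isolate}, with $m=n=N=1$; that lemma concerns $\GL_2$ only. For $l\geq1$ coprime to $q_0$, take
\[
\bm=(1,lL),\qquad\bn=(1,L),\qquad c_2=q=q_0L.
\]
The factor of $\phi_{\bc'}$ at $p$ is now $\Theta(h,1/q;lL,L)$. For $p\mid L$ the characters in this sum are trivial, so the factor is $(p-1)T_p$. For $p\mid q_0$, rescaling $x$ and $y$ shows that it is $\Theta(h,lL^2/q;1,1)$. By Lemma \ref{lem: local} (3), $\phi^{(L)}$ is a linear combination of these test functions, as $l$ runs over the reduced classes modulo $q_0$. So $\sigma$ is a pole for at least one $l$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor: Selberg}}]
If $\CE$ is empty, the holomorphy is Theorem \ref{thm: main} (1). Conversely, holomorphy excludes poles in $(0,1)$, so $\Sigma\cap(0,1)$ is empty by part (2), or by part (3) if $r=3$. By partial summation, the bound of Linnik type makes $Z$ holomorphic wherever all $\Re s_i>0$.
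\end{proof}

\subsection{ }\label{sec: signs}
The zeta function is sometimes summed over the signs of the $n_i$, as in \cite[\S 1]{Bu1}. We check that this sum has the same natural boundary. Let $\pi$ be an even twist of a representation $\pi_\xi$ from Lemma \ref{lem: dense}, and consider the effect of each sign on the argument of \S\ref{sec: isolate}.

The signs of the $n_j$ with $j\neq k,k+1,k+2$ play no role. The sign of $n_{k+2}$ affects only $\beta_\ell$. The sum of the two values of $\beta_\ell$ is congruent to $-2$ modulo $1-e(1/\ell)$, so it is nonzero and may replace $\beta_\ell$ in \eqref{eq: combination}. By \eqref{eq: Gauss}, changing the sign of $n_{k+1}$ multiplies the combination by $\prod_{p\in S}\chi_p(-1)=\omega_\infty(-1)=1$.

Changing the sign of $n=n_k$ leaves $P$ unchanged and replaces $W_F(g)$ by $W_F(\underline{-1}\,g)$, with $\underline{-1}\in G(\BQ)$. For $\phi^{(L)}$, every $P_p$ is fixed by $\underline{-1}$, being spherical or as in Lemma \ref{lem: ramified}. For the even principal series $\pi_\infty$, the function $|y|^{-1/2}\CJ(y)$ is given on the two half-lines by the same multiple of $J_{-\sigma}-J_\sigma$ and of $I_{-\sigma}-I_\sigma$ (see \cite{CPS} or \cite[\S 18]{Qi-Bessel}). So $b_-$ in \eqref{eq: Bessel at 0} is the same on both half-lines. By \eqref{eq: P infinity} and \eqref{eq: W of projection}, $\pi$ therefore contributes equally for $n$ and $-n$. Its coefficient in \eqref{eq: relation} is doubled, and the rest of the proof is unchanged.

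\end{document}
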